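\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\pd}{\partial}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Purely elastic waves in plane Couette flow]{Purely elastic traveling wave solutions to the Oldroyd-B equations in plane Couette flow}
\author{Claude}
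\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 76A10, 35C07; Secondary 35Q35, 76E30}
\keywords{Oldroyd-B fluid, plane Couette flow, traveling waves, subcritical instability}

\begin{document}

\begin{abstract}
We construct doubly periodic, three dimensional traveling waves for an inertialess Oldroyd-B fluid between two sliding plates, with no body force and no stress diffusion. The waves exist for every sufficiently dilute solution, at large Weissenberg numbers for which the laminar flow has only decaying normal modes. Hence creeping plane Couette flow of this fluid is not globally stable. The proof reduces the system to a resonant triad in an elastic critical layer, by means of a velocity averaging estimate, and solves the triad equations with the periods and the wave velocity among the unknowns. We know of no earlier existence proof for a purely elastic coherent structure in this flow.
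\end{abstract}
\maketitle

\section{Introduction}

Polymer solutions can flow chaotically when inertia is negligible. If the laminar streamlines are curved, the onset of this behavior is explained by a linear instability. Creeping plane Couette flow has no known instability of this kind. In 2005 Morozov and van Saarloos~\cite{MvS05} proposed that it nevertheless supports self-sustained waves of finite amplitude. Their evidence was a truncated amplitude expansion, and whether the equations have any such solution has remained open. In this paper we prove that they do, for dilute Oldroyd-B fluids.

\subsection{The Oldroyd-B equations, traveling formulation}

The fluid fills the slab $\{(x,y,z):|y|<1\}$. Its velocity $u$, pressure $p$, and positive definite conformation tensor $C$ obey
\begin{equation}\label{OB}
\begin{cases}
\Delta u-\nabla p+\frac bW\dv C=0,\qquad \dv u=0,\\
\pd_tC+u\cdot\nabla C-(\nabla u)C-C(\nabla u)^{\mathrm t}+\frac1W(C-I)=0,\\
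u=\pm e_1\quad\text{on }y=\pm1.
\end{cases}
\end{equation}
Here $(\nabla u)_{ij}=\pd_ju_i$, $W>0$ is the Weissenberg number, and $b>0$ is the ratio of the polymer viscosity to the solvent viscosity. The laminar solution is
\[
u=ye_1,\qquad C=I+W(e_1\otimes e_2+e_2\otimes e_1)+2W^2e_1\otimes e_1.
\]

We seek solutions that are steady in a frame moving with the velocity $ce_1+s/W$, where $|c|<1$ and $s$ is horizontal. They will have a layer of thickness $1/W$ at the level $y=c$. Accordingly we set
\[
\de=\frac1W,\quad \Lambda=bW^2,\quad Y=\frac{y-c}{\de},\quad E=\operatorname{diag}(\de,1,1),\quad D=(\pd_x,\de\pd_y,\de\pd_z),
\]
and define new unknowns $v$ and $\sigma$ in the moving frame by
\[
u=ye_1+\de^2v,\qquad ECE=C_\de+\sigma,\qquad C_\de=\begin{pmatrix}2+\de^2&1&0\\1&1&0\\0&0&1\end{pmatrix}.
\]
We also write
\[
\cT=Y\pd_x-s\cdot\nabla+\de v\cdot\nabla,\qquad B_{ij}=D_j(Ev)_i,\qquad A=e_1\otimes e_2+B.
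\]
Let $w=Sg$ solve $-\Delta w+\nabla q=g$, $\dv w=0$, with $w=0$ on the walls and with $w,q$ horizontally periodic. For periodic traveling waves, \eqref{OB} becomes
\begin{align}
(\cT+1)\sigma-A\sigma-\sigma A^{\mathrm t}&=BC_\de+C_\de B^{\mathrm t},\label{stress}\\
v&=\Lambda S(E^{-1}f),\qquad f_i=D_j\sigma_{ij}.\label{stokes}
\end{align}
Repeated indices are summed. Our task is to find a nonzero solution of this pair.

\subsection{Survey of previous work}

Purely elastic instability in curved flows was identified by Larson, Shaqfeh, and Muller~\cite{LSM}, and elastic turbulence by Groisman and Steinberg~\cite{GS}. For creeping plane Couette flow, Gorodtsov and Leonov~\cite{GL} found the spectrum of the upper convected Maxwell fluid, and Renardy~\cite{R92} proved its linear stability. Wilson, Renardy, and Renardy~\cite{WRR} studied the Oldroyd-B spectrum and found no instability.

Morozov and van Saarloos obtained approximate traveling waves in plane Couette flow~\cite{MvS05} and in channel flow~\cite{MvS19} by expanding in the amplitude of a damped eigenmode. The convergence of these expansions has not been established. Experiments in straight channels~\cite{PMWA} support a subcritical transition. The reviews~\cite{Rev1,Rev2} describe the problem and its history.

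Waves of the full equations have been computed in pressure driven flows, using various constitutive laws. See Page, Dubief, and Kerswell~\cite{PDK}, Buza et al.~\cite{BBPK}, Morozov~\cite{M22}, and, for pipes, Burns et al.~\cite{Burns}. These waves are related to a center mode of the curved velocity profile~\cite{KSS}, for which no Couette counterpart is known. Beneitez, Page, and Kerswell~\cite{BPK} computed non-laminar inertialess Couette flows, but theirs arise from a linear instability caused by added stress diffusion.

The rigorous theory of steady and periodic flows without stress diffusion goes back to Renardy~\cite{R85} and Guillop\'e and Saut~\cite{GuS}. It concerns small data and does not produce a second solution.

\subsection{Main results and discussion}

The three theorems below are proved in Section~\ref{conclusions}. The first gives the waves.

\begin{thm}[Existence of purely elastic waves]\label{T1}
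Let $c\in(-1,1)\setminus\{0\}$. There is $\Lambda_0>0$ such that for every $\Lambda_1\ge\Lambda_0$ there is $W_0$ with the following property. If
\[
W\ge W_0\quad\text{and}\quad\Lambda_0\le bW^2\le\Lambda_1,
\]
then \eqref{OB} has a classical, non-laminar traveling wave solution. The fields $u$, $p$, $C$ are periodic with respect to a horizontal lattice, $C$ is positive definite, and the wave velocity is $ce_1+O(1/W)$.
\end{thm}

In particular, every fluid with sufficiently small $b$ carries such waves on an interval of Weissenberg numbers of order $b^{-1/2}$. The rotation $(x,y,z)\mapsto(-x,-y,z)$ preserves \eqref{OB} and reverses $c$, so from now on we take $c<0$.

\begin{thm}[The shape of the waves]\label{T2}
Let $\ep>0$ be sufficiently small. After enlarging $\Lambda_0$ and $W_0$, the waves of Theorem~\ref{T1} can be chosen as follows. There are linearly independent horizontal vectors $k_1,k_2$, with a common $x$-component $a>0$, such that in the moving frame, with $\theta_j=k_j\cdot(x,z)$,
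\begin{align*}
aW^2u_2|_{y=c}&=2\ep\sin\theta_1+\kappa_*\ep^{3/2}\sin(\theta_2+\vartheta)+4\ep^{3/2}\sin(\theta_1+\theta_2)+O(\ep^4),\\
W^{-2}C_{11}|_{y=c}&=2+16\ep\cos\theta_1+O(\ep^{3/2}).
\end{align*}
Here $\vartheta\in\R$, $\kappa_*$ lies between two positive absolute constants, and the constants in the error terms are absolute. Moreover, as $W\to\infty$, $u-ye_1=O(W^{-2})$ uniformly, and $W^{-2}C_{11}-2=O(W^{-1/2})$ in $L^2$ of a period cell.
\end{thm}

The last result, which is elementary, shows that the waves do not come from a linear instability. It applies in the setting of Theorem~\ref{T1} for large $W_0$, since there $bW^{3/2}\le\Lambda_1W^{-1/2}$.

\begin{thm}[Nonexistence of neutral or growing modes]\label{T3}
Suppose that $W\ge1$ and $bW^{3/2}\le1/12$. The linearization of \eqref{OB} at the laminar flow has no smooth normal mode proportional to $e^{\lambda t+ik\cdot(x,z)}$ with $k\in\R^2$ and $\re\lambda\ge-1/(2W)$, apart from spatially constant pressures.
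\end{thm}

Thus a laminar flow whose normal modes all decay coexists with a three dimensional motion that persists forever. The waves also survive at sufficiently small positive Reynolds number, as we note after the proofs. Our results concern dilute solutions and do not give numerical values for $\Lambda_0$ and $W_0$. We do not claim that these waves lie on the branch predicted in~\cite{MvS05} at moderate $W$, and we do not determine their stability.

The mechanism is as follows. A wall-normal velocity at the level $y=c$ changes the polymer tension in the layer. The integral $F$ of this change across the layer vanishes at first order in the amplitude, but not at second and third order. The rest of the fluid sees a sheet of tangential force $\pd_xF$. In unbounded Stokes flow such a sheet induces no normal velocity on itself. Reflection from the nearer wall does induce one, and the effect decays exponentially with the wavenumber. On a nearly hexagonal lattice the feedback is therefore significant for just three pairs of modes. We solve their equations by adjusting the lattice, the wave velocity, and one complex amplitude.

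The analytic difficulty is that the loop from $v$ to $\sigma$ and back gains no derivatives and has a large coefficient. We overcome this with two facts. The double divergence of the stress is one derivative smoother than it appears. Moreover, the Stokes operator mainly sees averages across the layer, and shear transport regularizes such averages.

Several ingredients are borrowed. Taking the divergence of the constitutive law is Renardy's device~\cite{R85}. Lemma~\ref{avg} is a velocity averaging estimate in the sense of~\cite{GLPS}, proved with an arctangent multiplier of the type used for Couette flow in~\cite{BGM}. The strong effect of a small, thin defect at a critical level is known from Lin and Zeng~\cite{LZ}, and resonant triads in shear flow from Craik~\cite{Cr}. Adapting the periods to a few modes, and solving their equations for the speed and further parameters, is a technique of multiparameter bifurcation theory~\cite{Ki}, which Stevenson~\cite{St} applied to viscous roll waves.

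Section~\ref{linear} treats the transport and Stokes operators. Section~\ref{nonlinear} computes $F$, justifies the limit $W\to\infty$, and proves the theorems.

\subsection{Conventions of notation and function spaces}

Let $k_1,k_2$ be independent horizontal vectors with the same $x$-component $a>0$. We regard periodic functions as functions of $(\theta,y)\in\T^2\times(-1,1)$, where $\theta_j=k_j\cdot(x,z)$. Then
\[
\pd_x=a\pd_X,\qquad\pd_X=\pd_{\theta_1}+\pd_{\theta_2}.
\]
For $\ell\in\Z^2$, $g_\ell$ is the coefficient of $e^{i\ell\cdot\theta}$ in $g$. We set $k=\ell_1k_1+\ell_2k_2$, $n=\ell_1+\ell_2$, and $\br\ell=(1+|\ell|^2)^{1/2}$, so that $k_x=an$. We always choose $s$ with $s\cdot k_1=0$ and $s\cdot k_2=-\omega$, where $\omega\in[3,4]$. Thus $-s\cdot\nabla=\omega\pd_{\theta_2}$.

The norm $\|\cdot\|$ is that of $L^2(d\theta\,dY)$. It is $\de^{-1/2}$ times the norm of $L^2(d\theta\,dy)$. We write $\pd=(\pd_\theta,\pd_Y)$ and $\|g\|_j=\sum_{|\nu|\le j}\|\pd^\nu g\|$. A \emph{slab} is a part of the channel on which $Y$ ranges over an interval of length one. Set
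\[
|\phi|_\ell^2=\int_{-1}^1\big(|\pd_y\phi|^2+\br\ell^2|\phi|^2\big)dy,\qquad\|g\|_Z^2=\sum_\ell\br\ell^{-1}|g_\ell|_\ell^2.
\]
The space $Z$ consists of the functions with finite norm that vanish on the walls, and $Z_0\subset Z$ of those with no modes $n=0$. The sum spaces $\cS=L^2+Z$ and $\cS_0=L^2+Z_0$ carry the usual infimum norms, with $\|\cdot\|$ on $L^2$. Velocities are measured by
\begin{equation}\label{norm}
[v]=\de^{3/4}\big(\|\nabla v\|_6+\|\pd_X\nabla v\|_6+\de\|\nabla^2v\|_6\big)+\|\br{\pd_\theta}^6(1-\pd_X^2)v\|_{\cS}.
\end{equation}
In \eqref{norm}, the gradient and the components of $v$ are taken in the coordinates $(\theta,y)$. This gives a norm equivalent to the Cartesian one, and makes both $[v]$ and the condition $\dv v=0$ independent of the lattice.

Given $R>0$, we call a real field $v$ \emph{admissible} if it is divergence free, vanishes on the walls, and satisfies
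\[
[v]\le R,\qquad|\pd_xv_2|\le10^{-4}\ \text{ on }y=c.
\]
In Sections~\ref{linear} and~\ref{limit}, $(\Lambda,k_1,k_2)$ ranges over a compact set. Implicit constants, and the required smallness of $\de$, may depend on this set, on $c$, and on $R$. The constants never depend on $\de$.

\section{Linear Analysis}\label{linear}

Here we estimate the solution operators behind \eqref{stress} and \eqref{stokes}, uniformly in $\de$.

\subsection{Analysis of the transport operator}

Throughout this subsection $v$ is admissible and $\de$ is small. A hat denotes the Fourier transform in $(\theta,Y)$, with dual variable $\xi=(\ell,\eta)$.

\begin{lem}[Admissible fields]\label{adm}
The following hold.
\begin{enumerate}
\item $\de\nabla v$ and $\de D\nabla v$ are $O(\de^{1/4})$ in $\|\cdot\|_6$, and hence in $L^\infty$.
\item For $|\nu|\le6$ and $0\le j\le2$, $\pd^\nu\pd_x^jv$ is bounded in $\cS$, and in $\cS_0$ if $j\ge1$. In particular $v$, $\pd_xv$, $\pd_x^2v$ are uniformly bounded in $H^6(d\theta\,dY)$ on slabs.
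\item $v$ has a real extension $\tilde v$ to $\T^2\times\R$ for which $|\xi|\widehat{\tilde v}$ is bounded in $L^1$.
\end{enumerate}
\end{lem}

\begin{proof}
The first item follows from \eqref{norm} and the Sobolev inequality on slabs. It implies the second when $\pd^\nu$ contains $\pd_Y=\de\pd_y$. Otherwise $\pd^\nu\pd_x^jv$ is obtained from $\br{\pd_\theta}^6(1-\pd_X^2)v$ by a bounded multiplier in $\ell$, which vanishes at $n=0$ if $j\ge1$. The norm of $\cS$ controls the $L^2$ norm on slabs, because $\sup|\phi|^2\le\br\ell^{-1}|\phi|_\ell^2$ for $\phi\in H^1_0$.

For the third item, reflect $v$ oddly in each wall and multiply by a fixed cutoff in $y$. Each mode $\phi$ of the extension satisfies
\[
\|\hat\phi\|_{L^1}\lesssim\|\phi\|_{\cS}+\|\pd_Y\phi\|,\qquad\|\eta\hat\phi\|_{L^1}\lesssim\|\pd_Y\phi\|+\|\pd_Y^2\phi\|.
\]
For the first bound we split at $|\eta|=1$, and use $\|\hat\psi\|_{L^1}\lesssim\br\ell^{-1/2}|\psi|_\ell$ on the part in $Z$. Summing in $\ell$ with the Cauchy--Schwarz inequality finishes the proof.
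\end{proof}

Away from the layer $\pd_xv_2$ need not be small. However, it oscillates rapidly along trajectories there, and so causes little stretching. Let $J$ be the Jacobian matrix of the vector field $\cT$ in the coordinates $(x,Y,z)$.

\begin{lem}[Weak stretching]\label{stretch}
Along any trajectory of $\cT$, the propagators of $\dot w=Jw$ and $\dot w=Aw$ between times $t_1$ and $t_2$ have norm $\lesssim e^{|t_1-t_2|/30}$.
\end{lem}

\begin{proof}
By Lemma~\ref{adm}, both matrices have the form
\[
e_1\otimes e_2+\pd_xv_2\,e_2\otimes e_1+A'+O(\de^{1/4}).
\]
The bounded matrix $A'$ is $\pd_zv_2\,e_2\otimes e_3$ for $J$, and $\pd_xv_3\,e_3\otimes e_1$ for $A$. For large $\lambda$ put $\phi=Yv_2/(\lambda^2+Y^2)$. Then
\[
\phi=O(1/\lambda),\qquad\cT\phi=\frac{Y^2\pd_xv_2}{\lambda^2+Y^2}+O(1/\lambda).
\]
Replace $w_2$ by $w_2-\phi w_1$. Up to an error $O(1/\lambda)$ in the matrix, this changes the entry $\pd_xv_2$ to $\lambda^2\pd_xv_2/(\lambda^2+Y^2)$. Since $|\pd_Y\pd_xv_2|\lesssim\de^{1/4}$, the new entry has modulus at most $10^{-4}+O(\lambda\de^{1/4})$.

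Now replace $w_1$ by $w_1/100$, and rescale $w_3$ so that $A'$ has norm at most $1/100$. The resulting matrix has norm at most $2/100+O(\lambda^{-1}+\lambda\de^{1/4})$. This is below $1/30$ if we take $\lambda$ large and then $\de$ small.
\end{proof}

For $g\in L^2$, extended by zero outside the channel, define
\[
N(g)^2=\sum_\ell\int\mu|\hat g|^2d\eta,\qquad\mu=\frac{\de\br\ell|n|}{\varrho^2},\qquad\varrho^2=\eta^2+\de^2\br\ell^2.
\]
We write $N(g_\ell)$ for the contribution of one mode. If $n\ne0$ and $\phi\in H_0^1(-1,1)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{dual}
\Big|\int g_\ell\phi\,dY\Big|\lesssim(\br\ell|n|)^{-1/2}N(g_\ell)|\phi|_\ell.
\end{equation}
Hence $|\br{h,g}|\lesssim\|h\|_{\cS_0}(\|g\|+N(g))$.

\begin{lem}[Averaging]\label{avg}
If $g,\cT g\in L^2$, then $N(g)\lesssim\|g\|+\|\cT g\|_{\cS_0}$.
\end{lem}

\begin{proof}
Since $v$ vanishes on the walls, the zero extensions satisfy
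\[
Y\pd_xg+\omega\pd_{\theta_2}g+\de\dv(\tilde vg)=\cT g\quad\text{on }\T^2\times\R.
\]
Consider the real multiplier
\[
m(\xi)=\frac{n}{\sqrt{n^2+\varrho^2}}\arctan\frac{\eta}{\de\br\ell},\qquad\xi\in\R^3.
\]
It satisfies $|m|\lesssim1$ and $|\nabla_\xi m|\lesssim1/\varrho$. Since $\mu\le1$ wherever $\varrho>|n|$, we also have
\[
n\pd_\eta m=\frac{|n|\mu}{\sqrt{n^2+\varrho^2}}+O(1)\ge\frac{\mu}{\sqrt2}-O(1).
\]
Pair the transformed equation with $m\hat g$ and take real parts. The operator $Y\pd_x$ becomes $-an\pd_\eta$, and contributes $\frac a2\sum\int n\pd_\eta m|\hat g|^2$. The term with $\omega$ contributes nothing.

The symbol of $\de\nabla$ is $i\xi_\de$, where $\xi_\de=(\de k_x,\eta,\de k_z)$. As $\tilde v$ is real, the last term on the left is a quadratic form in $\hat g$ whose kernel is a constant multiple of
\[
\big(m(\xi)\xi_\de-m(\xi')\xi'_\de\big)\cdot\widehat{\tilde v}(\xi-\xi').
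\]
The function $m\xi_\de$ is uniformly Lipschitz, because $|\xi_\de|\lesssim\varrho$. By Lemma~\ref{adm} the form is $O(\|g\|^2)$. Altogether,
\[
N(g)^2\lesssim\|g\|^2+\|\cT g\|_{\cS_0}\big(\|g\|+N(g)\big).
\]
This proves the claim, since $N(g)$ is finite for fixed $\de$. To justify the pairing, first multiply $m$ by a nonnegative cutoff $\chi(\xi/r)$. The error bounds above are uniform in $r\ge1$, and we let $r\to\infty$.
\end{proof}

\begin{prop}[Transport estimate]\label{transport}
Consider tensors with at most three indices. Let $\mathcal Ag$ be a sum with one term for each index of $g$, in which $A$ or $-A^{\mathrm t}$ acts on that index. For $h\in H^6$, the equation $(\cT+1-\mathcal A)g=h$ has a unique solution in $L^2$. It belongs to $H^6$, and
\begin{equation}\label{trest}
\sum_{|\nu|\le6}\big(\|\pd^\nu g\|+N(\pd^\nu g)\big)\lesssim\sum_{|\nu|\le6}\|\pd^\nu h\|_{\cS_0}.
\end{equation}
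\end{prop}

\begin{proof}
First allow up to nine indices, each acted on by $A$, $-A^{\mathrm t}$, or $-J^{\mathrm t}$. The flow of $\cT$ preserves the channel and its volume. By Lemma~\ref{stretch}, and since $9/30<1/2$, integration along trajectories gives a unique $L^2$ solution, with $\|g\|\lesssim\|h\|$. The same is true for the adjoint equation.

Let $g^*$ solve the adjoint equation with right side $g$. Lemma~\ref{avg} gives $\|g^*\|+N(g^*)\lesssim\|g\|$. Therefore $\|g\|^2=\br{h,g^*}\lesssim\|h\|_{\cS_0}\|g\|$. Applying Lemma~\ref{avg} to $g$ itself, we obtain
\begin{equation}\label{base}
\|g\|+N(g)\lesssim\|h\|_{\cS_0}.
\end{equation}

Now let $1\le j\le6$. The $j$th derivative of $g$ in $(x,Y,z)$ solves an equation of this kind with $j$ more indices. Its right side consists of $\pd^jh$ and of products
\[
\pd^iv\,\pd^{j+1-i}g\quad(2\le i\le j),\qquad\pd^iA\,\pd^{j-i}g\quad(1\le i\le j).
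\]
If $i\le4$, the first factor is bounded, by Lemma~\ref{adm}. If $i\ge5$, then $j\ge5$ and at most two derivatives fall on $g$. In that case we estimate the factors in $L^2$ and $L^\infty$ on each slab, using $H^2\subset L^\infty$. Every product thus has norm $\lesssim\|g\|_{j-1}$, and \eqref{trest} follows from \eqref{base} by induction.

It remains to justify $g\in H^6$. For fixed $\de$ the coefficients lie in $H^7$, so $\pd_tg+\cT g=\mathcal Ag$ is well posed in $H^6$. The same differentiated equations and Duhamel's formula show that its solution operator grows there at most like $e^{t/2}$. Integrating against $e^{-t}dt$ gives the assertion.
\end{proof}

\subsection{Analysis of the Stokes operator}

We use the energy identity for $S$ and the classical estimate $\|Sg\|_{H^{j+2}}\lesssim\|g\|_{H^j}$, $j\ge0$, in the variables $(\theta,y)$; see~\cite[Chapter I]{Te}. Note that $S$ acts on each mode separately.

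\begin{lem}[Stokes estimates]\label{Sest}
We have $\|\nabla^2Sg\|_6\lesssim\|g\|_6$ and $\|\nabla S\dv\tau\|\lesssim\|\tau\|$. Moreover,
\begin{align}
|(S\de^{-1}g)_\ell|_\ell&\lesssim(\br\ell|n|)^{-1/2}N(g_\ell)\qquad(n\ne0),\label{S1}\\
\|\pd_xS\dv\tau\|&\lesssim\de^{1/8}\big(\|\tau\|+N(\tau)\big).\label{S2}
\end{align}
\end{lem}

\begin{proof}
For the first bound, apply the classical estimate of order $j$ to $\de^j\br{\pd_\theta}^{6-j}g$, for $0\le j\le6$. The energy identity gives the second bound and, with \eqref{dual}, also \eqref{S1}.

For \eqref{S2} we use $\br{\pd_xS\dv\tau,g}=\br{\tau,\pd_x\nabla Sg}$. The function $\psi=\br\ell(\nabla Sg)_\ell$ satisfies $\|\psi\|+\br\ell^{-1}\|\pd_y\psi\|\lesssim\|g_\ell\|$. Extension by zero maps $H^1$ of an interval of length at least two into $H^{1/4}(\R)$, with a uniform bound. Using this in the variable $\br\ell y$ gives
\[
\big\|(\varrho/\de\br\ell)^{1/4}\hat\psi\big\|\lesssim\|g_\ell\|.
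\]
Hence $\|\pd_xS\dv\tau\|$ is controlled by the $L^2$ norm of $\hat\tau$ times the weight
\[
\frac{|n|}{\br\ell}\Big(\frac{\de\br\ell}{\varrho}\Big)^{1/4}\lesssim(\de\mu)^{1/8}\le\de^{1/8}(1+\mu)^{1/2}.\qedhere
\]
\end{proof}

We next compute the normal velocity caused by a tangential force. Let $G_\kappa(y,y')$ be the Green function of $(\pd_y^2-\kappa^2)^2$ on $H_0^2(-1,1)$. Put
\[
\gamma(\kappa)=\pd_{y'}G_\kappa(c,c),\qquad\fh=1+c\in(0,1).
\]

\begin{lem}[Reflection from the wall]\label{wall}
For a scalar $g$ and $\ell\ne0$, the field $w=S(\pd_xg\,e_1)$ satisfies
\begin{equation}\label{green}
(w_2)_\ell(c)=k_x^2\int_{-1}^1\pd_{y'}G_{|k|}(c,y')g_\ell(y')\,dy'.
\end{equation}
The kernel $\pd_{y'}G_\kappa(c,\cdot)$ is bounded in $H^1$, uniformly in $\kappa$. Finally,
\[
\gamma(\kappa)=\tfrac12\fh^2e^{-2\fh\kappa}(1+o(1))\quad\text{as }\kappa\to\infty.
\]
\end{lem}

\begin{proof}
Eliminating the pressure gives $\Delta^2w_2=\pd_y\pd_x^2g$, with $w_2=\pd_yw_2=0$ on the walls. This yields \eqref{green}. For $G=G_\kappa(c,\cdot)$ we have
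\[
\|G''\|_{L^2}^2\le\|G''-\kappa^2G\|_{L^2}^2=G(c)\lesssim\|G''\|_{L^2},
\]
which is the uniform bound.

Let $\Gamma_y=-e^{-\kappa|y-\cdot|}/(2\kappa)$. Let $\Pi$ be the orthogonal projection of $L^2(-1,1)$ onto the span of $e_\pm=\sqrt{2\kappa}\,e^{-\kappa(1\mp y)}$. This span is the orthogonal complement of $(\pd_y^2-\kappa^2)H_0^2$, so
\[
G_\kappa(y,y')=\br{(1-\Pi)\Gamma_y,\Gamma_{y'}}.
\]
The Gram matrix of $e_\pm$ is $I+O(\kappa e^{-2\kappa})$. Since $\fh<1$, all terms of $\gamma$ that involve $e_+$ are $o(e^{-2\fh\kappa})$. Up to errors of the same size, direct integration gives
\[
\br{\Gamma_c,\pd_c\Gamma_c}=\frac{e^{-2\fh\kappa}}{8\kappa^2},\qquad\br{\Gamma_c,e_-}\br{\pd_c\Gamma_c,e_-}=-\frac{e^{-2\fh\kappa}}2\Big(\fh^2-\frac1{4\kappa^2}\Big).
\]
Subtracting the second expression from the first proves the lemma.
\end{proof}

\section{Nonlinear Analysis}\label{nonlinear}

We first study the formal limit of \eqref{stress} as $\de\to0$. We then justify this limit and solve the full problem.

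\subsection{Analysis of the critical layer}\label{layer}

Replace $v_2$ by $V(\theta)/a$, rename $aY$ as $Y$, and set $\de=0$. The components $\sigma=(\sigma_{11},\sigma_{12},\sigma_{22})$ then obey a closed system on $\T^2\times\R$:
\begin{equation}\label{CL}
(Y\pd_X+\omega\pd_{\theta_2}+1)\sigma-(2\sigma_{12},\sigma_{22},0)=\cN_V(C_0+\sigma),
\end{equation}
where
\[
C_0=(2,1,1),\qquad\cN_Vg=-V\pd_Yg+\pd_XV\,(0,g_1,2g_2).
\]
On the mode $\ell$, the inverse $\cR$ of the left side is
\begin{equation}\label{Rinv}
\cR g=\Big(\frac{g_1}L+\frac{2g_2}{L^2}+\frac{2g_3}{L^3},\ \frac{g_2}L+\frac{g_3}{L^2},\ \frac{g_3}L\Big),\qquad L=1+inY+i\omega\ell_2.
\end{equation}
We define $F[V]$ by $F[V]_\ell=\int_\R(\sigma_{11})_\ell\,dY$ for $n\ne0$, and $F[V]_\ell=0$ for $n=0$. Fix $\ep_*\in(0,1)$ so that $\|V\|_{H^{20}}\le\ep_*$ implies $|\pd_XV|\le\frac12 10^{-4}$. The constants in this subsection do not depend on $\omega\in[3,4]$.

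\begin{lem}[Expansion of the tension]\label{expand}
Let $V$ be real with $\|V\|_{H^{20}}\le\ep_*$. Then \eqref{CL} has a unique solution in $L^2$, and $\|F[V]\|_{H^8}\lesssim1$. Let $F^{(j)}$ be defined like $F$ from $\sigma^{(j)}=(\cR\cN_V)^jC_0$. For $j\le3$, $F^{(j)}$ comes from a bounded $j$-linear map $(H^{20})^j\to H^8$, and
\[
F=F^{(1)}+F^{(2)}+F^{(3)}+O(\|V\|_{H^{20}}^4)\quad\text{in }H^8.
\]
\end{lem}

\begin{proof}
Since $\cN_VC_0=\pd_XV(0,2,2)$, formula \eqref{Rinv} gives $\|\sigma^{(1)}\|_{H^{19}}\lesssim\|V\|_{H^{20}}$. The operator $\cR$ is bounded on every $H^j$, because the free flow grows only polynomially. The operator $\cN_V$ costs one derivative. Hence $\|\sigma^{(j)}\|_{H^{10}}\lesssim\|V\|_{H^{20}}^j$ for $j\le3$.

The proof of Lemma~\ref{stretch}, with $\phi=0$, applies to the flow of $Y\pd_X+\omega\pd_{\theta_2}+V\pd_Y$. The derivatives of $V$ that we need are bounded, and $11/30<1/2$. So the last paragraph of the proof of Proposition~\ref{transport} shows that $\cR^{-1}-\cN_V$ has a bounded inverse on $L^2$ and on $H^9$. The solution is therefore
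\[
\sigma=\sigma^{(1)}+\sigma^{(2)}+\sigma^{(3)}+(\cR^{-1}-\cN_V)^{-1}\cN_V\sigma^{(3)},
\]
and the last term is $O(\|V\|_{H^{20}}^4)$ in $H^9$.

For each of these four terms, the first component of its equation bounds $Y\pd_X\sigma_{11}$ in $H^8$ by the corresponding power of $\|V\|_{H^{20}}$. As $\br Y^{-1}\in L^2$, we may integrate the modes $n\ne0$ in $Y$.
\end{proof}

Set $\theta_3=\theta_1+\theta_2$ and $(n_1,n_2,n_3)=(1,1,2)$. We call the six modes $e^{\pm i\theta_j}$ \emph{active}. For scalar functions on $\T^2$, the subscript $j$ denotes the coefficient of $e^{i\theta_j}$. With $\alpha=2+i\omega$ and $\beta=3+i\omega$, define
\begin{equation}\label{QM}
Q=\frac{64}{\alpha^3}+\frac{96}{\alpha^4},\qquad M=\frac{16\,\mathfrak n}{\alpha^3\beta^4},
\end{equation}
where
\[
\mathfrak n=32\omega^4-171\omega^2-648+i\omega(2\omega^4-156\omega^2-378).
\]

\begin{prop}[Triad coefficients]\label{triad}
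Let $V=V^\flat+V^\sharp$, where
\[
V^\flat=-2\pd_X\re\sum_{j=1}^3P_je^{i\theta_j},\qquad P_1=\ep,\qquad P_2,P_3=O(\ep^{3/2}),\qquad\|V^\sharp\|_{H^{20}}\le\ep^4.
\]
As $\ep\to0$, the coefficients of $F=F[V]$ satisfy
\[
\frac{F_1}{2\pi}=\bar QP_3\bar P_2-2\ep^3+O(\ep^4),\quad\frac{F_2}{2\pi}=Q\ep P_3+O(\ep^{7/2}),\quad\frac{F_3}{2\pi}=M\ep^2P_3+O(\ep^4).
\]
\end{prop}

\begin{proof}
By Lemma~\ref{expand} we may discard $V^\sharp$ and all terms beyond the cubic ones. Each remaining term corresponds to an ordered list of at most three active phases, in the order in which they are applied. Cubic terms with two or more factors of size $\ep^{3/2}$ are $O(\ep^4)$, and every cubic term of $F_2$ is $O(\ep^{7/2})$.

The integrand of each term is rational in $Y$ and is $O(Y^{-2})$. Its poles are zeros of the symbols $L$ of the partial sums of the list, and such a zero lies in the lower half-plane only if $n<0$. Thus a list contributes only if some partial sum has $n<0$. This leaves
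\[
\begin{array}{ll}
F_1:&(-\theta_2,\theta_3),\quad(-\theta_1,\theta_1,\theta_1),\\
F_2:&(-\theta_1,\theta_3),\\
F_3:&(-\theta_1,\theta_1,\theta_3),\quad(-\theta_1,\theta_3,\theta_1).
\end{array}
\]

For the lists starting with $-\theta_1$, put $\zeta=1-iY$ and $q=1/\zeta$. Then $\frac1{2\pi}\int dY$ is the residue at $\zeta=0$. The symbols $L$ of the phases $-\theta_1,0,\theta_1,\theta_2,\theta_3$ are
\[
\zeta,\qquad1,\qquad2-\zeta,\qquad\alpha-\zeta,\qquad\beta-2\zeta.
\]
Apart from its amplitude, a phase with index $n$ acts through $\cN_ng=n\pd_\zeta g+n^2(0,g_1,2g_2)$. All residues follow from
\begin{equation}\label{res}
\operatorname*{Res}_{\zeta=0}\frac{q^r}{(L_0-n\zeta)^j}=\binom{j+r-2}{r-1}\frac{n^{r-1}}{L_0^{j+r-1}}.
\end{equation}

The first step produces $g=(4q^2+4q^3,\ 2q+2q^2,\ 2q)$, and
\[
\cN_2g=(-16q^3-24q^4,\ 12q^2+8q^3,\ 16q+12q^2).
\]
Applying \eqref{Rinv} with $L=\alpha-\zeta$, and then \eqref{res}, gives $Q$. For $(-\theta_2,\theta_3)$ we use $\zeta=1-iY-i\omega$ instead. The final symbol is then $\bar\alpha-\zeta$, and we get $\bar Q$.

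The list $(-\theta_1,\theta_1)$ produces
\[
g^0=(8q+8q^2-8q^3-12q^4,\ 4q+4q^2,\ 4q+2q^2),
\]
and we compute
\begin{align*}
\cN_1g^0&=(-8q^2-16q^3+24q^4+48q^5,\ 8q+4q^2-16q^3-12q^4,\ 8q+4q^2-4q^3),\\
\cN_2g^0&=(-16q^2-32q^3+48q^4+96q^5,\ 32q+24q^2-48q^3-48q^4,\ 32q+24q^2-8q^3).
\end{align*}
With $L=2-\zeta$, the three components of $\cN_1g^0$ contribute $-1-3+2=-2$. With $L=\beta-2\zeta$, the vector $\cN_2g^0$ contributes
\[
M'=\frac{32}{\beta^2}+\frac{128}{\beta^3}-\frac{480}{\beta^4}-\frac{1920}{\beta^5}.
\]

For the last list put $p=1/(\beta-2\zeta)$. Integration by parts moves $\cN_1$ onto the row $(p,2p^2,2p^3)$ and turns it into $(0,-4p^3,-12p^4)$. The contribution is therefore
\begin{align*}
M''&=-\operatorname*{Res}_{\zeta=0}\Big[\frac{4p^3(12q^2+8q^3)}{\alpha-\zeta}+\Big(\frac{4p^3}{(\alpha-\zeta)^2}+\frac{12p^4}{\alpha-\zeta}\Big)(16q+12q^2)\Big]\\
&=-\frac{112}{\alpha^2\beta^3}-\frac{128}{\alpha^3\beta^3}-\frac{480}{\alpha\beta^4}-\frac{624}{\alpha^2\beta^4}-\frac{1920}{\alpha\beta^5}.
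\end{align*}
Since $\beta=\alpha+1$,
\[
\tfrac1{16}\alpha^3\beta^4(M'+M'')=2\alpha^5+12\alpha^4-20\alpha^3-157\alpha^2-54\alpha-8=\mathfrak n.\qedhere
\]
\end{proof}

\begin{lem}[Signs]\label{signs}
For $\omega\in[3,4]$ we have $\im M<0$ and $\chi(\omega):=\arg\bar Q^2\in(0,\pi/2)$. Moreover, $\re M(3)>0>\re M(4)$.
\end{lem}

\begin{proof}
We have the following values, where the last two columns are given up to positive factors:
\[
\begin{array}{c|ccc}
\omega&\mathfrak n&\alpha^3\beta^4&-\bar Q\\\hline
3&405-4860i&46-9i&1553+126i\\
4&4808-9448i&41+38i&241+112i
\end{array}
\]
The signs of $\re M$ follow from $405\cdot46+4860\cdot9>0$ and $4808\cdot41-9448\cdot38<0$.

Both $\re\mathfrak n$ and $-\im\mathfrak n$ increase on $[3,4]$, so the table gives $\arg\mathfrak n\in(-\pi/2,-\pi/4)$. The argument $3\arctan(\omega/2)+4\arctan(\omega/3)-2\pi$ of $\alpha^3\beta^4$ increases from $-\arctan\frac9{46}$ to $\arctan\frac{38}{41}$. Hence $\arg M\in(-3\pi/4,0)$.

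Finally, $Q=32(7+2i\omega)/\alpha^4$. The argument $4\arctan(\omega/2)-\arctan(2\omega/7)-\pi$ of $-\bar Q$ increases from $\arctan\frac{126}{1553}$ to $\arctan\frac{112}{241}$, and so it stays in $(0,\pi/4)$.
\end{proof}

\subsection{Analysis of the large Weissenberg number limit}\label{limit}

For admissible $v$, let $\sigma$ be the solution of \eqref{stress} given by Proposition~\ref{transport}, and set
\[
\Psi(v)=\Lambda S(E^{-1}f).
\]
Let $\tr v$ be the projection of $v_2|_{y=c}$ onto the modes $|\ell|\le\log(1/\de)$. Let $\cG$ be the multiplier
\[
\cG_\ell=\Lambda a^2n^2\gamma(|k|),\qquad\cG_0=0.
\]

\begin{prop}[Thin layer limit]\label{thin}
Consider a sequence along which $\de\to0$, the parameters $(\Lambda,k_1,k_2,\omega)$ converge, $v$ is admissible, and $a\tr v\to V$ in $L^2$, where $\|V\|_{H^{20}}\le\ep_*$. Then
\[
\limsup\,[\Psi(v)]\le C_*\qquad\text{and}\qquad a\tr\Psi(v)\to\cG F[V]\ \text{ in }H^{20}.
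\]
The constant $C_*$ depends only on $c$ and on the compact set of parameters. In particular, it is independent of $R$.
\end{prop}

\begin{proof}
\emph{Step 1: bounds on the stress.} Put $d=D\cdot f$. We have $D_l\cT=\cT D_l+A_{kl}D_k$ and $D\cdot(Ev)=0$. Differentiating \eqref{stress} therefore gives
\begin{align}
(\cT+1)D_l\sigma+A_{kl}D_k\sigma-AD_l\sigma-(D_l\sigma)A^{\mathrm t}&=(D_lB)(C_\de+\sigma)+(C_\de+\sigma)D_lB^{\mathrm t},\label{Dsig}\\
(\cT+1)f-Af&=(C_\de+\sigma)_{jk}D_jD_k(Ev),\label{feq}\\
(\cT+1)d&=D_i\sigma_{jk}\,D_jB_{ik}.\label{deq}
\end{align}
The entries of $B$ are $\pd_xv_2$, $\pd_xv_3$, and bounded multiples of entries of $\de\nabla v$. By Lemma~\ref{adm}, the derivatives $\pd^\nu B$ and $\pd^\nu DB$ with $|\nu|\le6$ are bounded in $\cS_0$. Since $H^6$ is an algebra on each slab, multiplication by $DB$ is bounded for $\|\cdot\|_6$.

Apply Proposition~\ref{transport}, including its uniqueness assertion, to \eqref{stress}, \eqref{Dsig}, and \eqref{deq}, in this order. We obtain
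\begin{equation}\label{allb}
\sum_{|\nu|\le6}\big(\|\pd^\nu g\|+N(\pd^\nu g)\big)\lesssim1\qquad\text{for }g=\sigma,\ f,\ d.
\end{equation}
The $(1,1)$ entry of the right side of \eqref{stress} involves only $\de\nabla v$. Solving that component of the equation for $Y\pd_x\sigma_{11}$ gives
\begin{equation}\label{tail}
\|\br Y\pd_x\sigma_{11}\|\lesssim1.
\end{equation}
For $\phi\in H^1(-1,1)$ we have $|\phi(y)-\phi(c)|\lesssim|\de Y|^{1/4}\|\phi\|_{H^1}$. Hence, uniformly over the modes with $n\ne0$,
\begin{equation}\label{sheet}
\int(\sigma_{11})_\ell\,\phi\,dY=I_\ell\,\phi(c)+O(\de^{1/4}\|\phi\|_{H^1}),\qquad I_\ell=\int(\sigma_{11})_\ell\,dY=O(1).
\end{equation}

\emph{Step 2: the limit of $I_\ell$.} By Lemma~\ref{adm}, the traces $v_2|_{y=c}$ are bounded in $H^5$. They therefore converge to $V/a$ in $C^1$. Since $\pd_Yv_2$ and $\pd_Y\pd_xv_2$ tend to zero uniformly, $v_2$ and $\pd_xv_2$ converge locally uniformly in $(\theta,Y)$ to $V/a$ and $\pd_XV$.

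By \eqref{allb}, every subsequence has a further subsequence along which $\sigma$ converges in $C^1_{\mathrm{loc}}$ to an element of $H^6(\T^2\times\R)$. After the change $Y\mapsto aY$, the upper left block of this limit solves \eqref{CL}. It is thus the solution from Lemma~\ref{expand}. The bound \eqref{tail} controls the tails of the integrals, so $I_\ell\to F[V]_\ell/a$.

\emph{Step 3: two forms of the force.} Directly from the definitions,
\begin{equation}\label{forms}
E^{-1}f=\de^{-1}\pd_x\sigma_{11}\,e_1+\dv\sigma',\qquad\pd_x(E^{-1}f)=\de^{-1}d\,e_1+\dv\tau,
\end{equation}
where
\[
\sigma'=\begin{pmatrix}0&\sigma_{12}&\sigma_{13}\\\sigma_{12}&\de\sigma_{22}&\de\sigma_{23}\\\sigma_{13}&\de\sigma_{23}&\de\sigma_{33}\end{pmatrix},\qquad\tau=\begin{pmatrix}0&-f_2&-f_3\\f_2&0&0\\f_3&0&0\end{pmatrix}.
\]
Write $\Psi=\Psi(v)$. By Lemma~\ref{Sest} and \eqref{allb},
\begin{equation}\label{easy}
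\de\|\nabla^2\Psi\|_6\lesssim1,\qquad\sum_\ell\br\ell^{12}|(S\dv\sigma')_\ell|_\ell^2\lesssim\de.
\end{equation}
On the modes $n=0$ we have $\Psi=\Lambda S\dv\sigma'$. On the other modes we have $\pd_x\Psi=w'+w''$, with $w'=\Lambda S(\de^{-1}d\,e_1)$ and $w''=\Lambda S\dv\tau$. We restrict $w'$ and $w''$ to those modes. Lemma~\ref{Sest} gives
\begin{equation}\label{ww}
\sum_\ell\br\ell^{13}|n|\,|w'_\ell|_\ell^2\lesssim1,\qquad\|\br{\pd_\theta}^6\nabla w''\|\lesssim1,\qquad\|\br{\pd_\theta}^6\pd_xw''\|\lesssim\de^{1/8}.
\end{equation}

\emph{Step 4: the bound on $[\Psi]$.} In $\|\nabla\Psi\|_6+\|\pd_X\nabla\Psi\|_6$, the terms containing $\pd_Y$ are $O(1)$ by the first part of \eqref{easy}. The other terms are $O(\de^{-1/2})$, by \eqref{easy} and \eqref{ww}. So the first summand of $[\Psi]$ in \eqref{norm} is $O(\de^{1/4})$.

In the second summand, the modes $n=0$ contribute $O(\de^{1/2})$, measured in $Z$. Fix $\ell_0\ge1$. On the modes with $n\ne0$ and $|\ell|>\ell_0$, the field $(1-\pd_X^2)\Psi$ is obtained from $\pd_xw'+\pd_xw''$ by a bounded multiplier. We measure $\pd_xw'$ in $Z$ and $\pd_xw''$ in $L^2$. By \eqref{ww}, these modes contribute $O(\ell_0^{-1/2}+\de^{1/8})$.

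For the finitely many remaining modes, use the first formula in \eqref{forms}, the energy identity for $S$, and \eqref{sheet}. Since $|\phi(c)|\le\br\ell^{-1/2}|\phi|_\ell$, we find
\[
\limsup|\Psi_\ell|_\ell\le C'\br\ell^{1/2}|F[V]_\ell|,
\]
with $C'$ independent of $R$. Measure these modes in $Z$ and let $\ell_0\to\infty$. This bounds $\limsup\,[\Psi]$ by a constant independent of $R$ times $\|F[V]\|_{H^8}$. Lemma~\ref{expand} now gives the first conclusion.

\emph{Step 5: the trace.} Combining \eqref{forms}, Lemma~\ref{wall}, \eqref{sheet}, and \eqref{easy}, we get
\[
(\Psi_2)_\ell(c)=\cG_\ell I_\ell+O(\br\ell^2\de^{1/4}),
\]
where the first term is absent if $n=0$. On the modes $|\ell|\le\log(1/\de)$ the errors tend to zero in $H^{20}$. The numbers $I_\ell$ are bounded and $\cG_\ell$ decays exponentially. Step 2 and dominated convergence give the second conclusion.
\end{proof}

\subsection{Conclusions}\label{conclusions}

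We begin with the linear statement.

\begin{proof}[Proof of Theorem~\ref{T3}]
Take $c=0$ and $s=0$, and put $L=1+W\lambda+ik_xY$, so that $\re L\ge1/2$. In this proof all norms are taken in $L^2(dy)$. The time dependent, linearized forms of \eqref{feq} and \eqref{deq} are
\[
Lf-f_2e_1=\mathcal P(Ev),\qquad Ld=0,\qquad\mathcal P=-2k_x^2+2i\de k_x\pd_y+\de^2\Delta.
\]
For $\phi\in H^2\cap H_0^1$, each of $|k|^2\|\phi\|$, $|k|\|\phi'\|$, and $|k|^{3/2}\sup|\phi|$ is at most $\|\Delta\phi\|$. Also $|k_x|\|L^{-1}\|^2\le2\pi\de$. Since $\de\le1$ and $\Lambda\de^{1/2}=bW^{3/2}$, it follows that
\begin{equation}\label{small}
\Lambda\|L^{-1}\mathcal P\phi\|\le\Lambda\big(2\sqrt{2\pi\de}+4\de+2\de^2\big)\|\Delta\phi\|\le\tfrac{19}{20}\|\Delta\phi\|.
\end{equation}

As $\dv(E^{-1}f)=d/\de=0$, the Stokes equation gives $\Delta(\Delta v_2+\Lambda L^{-1}\mathcal Pv_2)=0$. Testing with $v_2\in H_0^2$ and using \eqref{small}, we obtain $v_2=0$, and so $f_2=0$.

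Next, $\psi=\pd_zv_1-\pd_xv_3$ vanishes on the walls and satisfies $\Delta\psi+\Lambda L^{-1}\mathcal P\psi=0$. By \eqref{small}, $\psi=0$. If $k\ne0$, incompressibility now gives $v=0$. If $k=0$, then $v_1$ and $v_3$ themselves satisfy the equation for $\psi$, and again $v=0$. The linearized equation for $\sigma$ is triangular with diagonal $L$, so $\sigma=0$ as well.
\end{proof}

For the existence theorem we choose $\ep$, then $\Lambda_0$, then $R$, and finally $W_0$.

\begin{proof}[Proof of Theorem~\ref{T1}]
\emph{Step 1: the amplitudes.} By Lemma~\ref{signs} there is $\varphi_0>0$ such that $\chi(\omega)-\varphi\in(0,\pi/2)$ whenever $\omega\in[3,4]$ and $|\varphi|\le\varphi_0$. For
\[
(r,\varphi,\omega)\in[1,3]\times[-\varphi_0,\varphi_0]\times[3,4],
\]
define $V^\flat$ as in Proposition~\ref{triad}, with
\[
P_1=\ep,\qquad P_2=iQ\rho e^{i\varphi}\ep^{3/2},\qquad P_3=\ep^{3/2},\qquad\rho=\frac{r}{|Q|^2\sin(\chi-\varphi)}.
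\]
Let $V=V^\flat+V^\sharp$, where $V^\sharp$ is real, has no active modes, and satisfies $\|V^\sharp\|_{H^{20}}\le\ep^4$. Then $V_j=-in_jP_j$, and Proposition~\ref{triad} gives
\begin{equation}\label{ratios}
\begin{aligned}
F_1/V_1&=2\pi\ep^2\big(r\cot(\chi-\varphi)+i(r-2)+O(\ep)\big),\\
F_2/V_2&=2\pi\ep\big(\rho^{-1}e^{-i\varphi}+O(\ep)\big),\\
F_3/V_3&=\pi\ep^2\big(-\im M+i\re M+O(\ep^{1/2})\big).
\end{aligned}
\end{equation}
Fix $\ep$ small. Then all these $V$ satisfy $\|V\|_{H^{20}}\le\ep_*$, and the real parts in \eqref{ratios} lie in a fixed compact subset of $(0,\infty)$. The three imaginary parts have strictly opposite signs on the pairs of faces $r=1,3$, $\varphi=\pm\varphi_0$, and $\omega=3,4$, respectively.

\emph{Step 2: the lattice.} For large $\Lambda$, let $K$ be the large root of $\Lambda K^2e^{-2\fh K}=1$. Given $t\in[-T,T]^3$, choose $k_1,k_2$, depending continuously on $t$, so that
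\[
|k_1|=K+t_1,\qquad|k_2|=K+t_2,\qquad|k_1+k_2|=K+t_3,
\]
with $k_1-k_2$ parallel to the $z$-axis and $a>0$. As $\Lambda\to\infty$ with $T$ fixed,
\[
\frac aK\to\frac12,\qquad|k|=(K+O(1))\big(\ell_1^2-\ell_1\ell_2+\ell_2^2\big)^{1/2}.
\]
The quadratic form equals $1$ on the active modes, and is at least $3$ on the other nonzero modes. By Lemma~\ref{wall}, uniformly in $t$,
\[
\cG_j\to\tfrac18n_j^2\fh^2e^{-2\fh t_j}\quad(j=1,2,3),\qquad\sup_{\ell\text{ not active}}\br\ell^{20}|\cG_\ell|\to0.
\]
We can therefore fix $T$, and then $\Lambda_0$, so that the following hold for $\Lambda\ge\Lambda_0$ and all $V$ from Step 1.
\begin{enumerate}
\item[(a)] $K/3<a<K$, and the inactive part of $\cG F[V]$ has $H^{20}$ norm at most $\ep^4/4$.
\item[(b)] Let $\mathcal B$ be the box of the six parameters $(r,\varphi,\omega,t_1,t_2,t_3)$, and put $\mathfrak r_j=\cG_jF_j/V_j$. The six functions
\[
\im\mathfrak r_1,\quad\im\mathfrak r_2,\quad\im\mathfrak r_3,\quad\re\mathfrak r_1-1,\quad\re\mathfrak r_2-1,\quad\re\mathfrak r_3-1
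\]
have fixed, strictly opposite signs on the corresponding six pairs of faces of $\mathcal B$.
\end{enumerate}

\emph{Step 3: an invariant set.} From now on $\Lambda\in[\Lambda_0,\Lambda_1]$, so the parameters range over a compact set. Fix a real $\phi\in C_c^\infty(-1,1)$ with $\phi(c)=1$. For active $\ell$, let $\mathcal E(e^{i\ell\cdot\theta})$ be the field with $(\theta,y)$-components
\[
a^{-1}\big(i\ell|\ell|^{-2}\phi',\ \phi\big)e^{i\ell\cdot\theta}.
\]
Let $\mathcal E$ annihilate the other modes. Then $\mathcal EV$ is divergence free, and $[\mathcal EV]\lesssim\|V\|_{L^2}$ uniformly in $\de$.

Let $\mathcal K$ be the set of real divergence free fields $w$ that vanish on the walls and satisfy
\[
[w]\le R_0,\qquad\|\tr w\|_{H^{20}}\le\ep^4/K,\qquad\tr w\text{ has no active modes}.
\]
For fixed $\de$ and $\Lambda$, this set is convex, compact in $L^2$, and independent of the point of $\mathcal B$. To a point of $\mathcal B\times\mathcal K$ we associate $v=\mathcal EV^\flat+w$. Then $a\tr v$ has the form considered in Step 1, and $[v]\le R$ for some $R=R_0+O(1)$. The trace $v_2|_{y=c}$ is bounded in $H^5$, so it differs from $\tr v$ by $o(1)$ in $C^1$ as $\de\to0$. Hence $v$ is admissible for small $\de$. Define
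\[
w^+=\Psi(v)-\mathcal E\big(a\tr\Psi(v)\big),\qquad\mathfrak r_j^+=\big(a\tr\Psi(v)\big)_j\big/V_j.
\]
We have $[w^+]\le C''[\Psi(v)]$ with $C''$ independent of $R$ and $\de$. Set $R_0=C''C_*+2$.

We claim that, for all small $\de$ and uniformly in $\Lambda$,
\begin{equation}\label{inv}
[w^+]\le R_0-1,\qquad\|\tr w^+\|_{H^{20}}\le\tfrac45\ep^4/K,\qquad\mathfrak r^+\text{ has the signs in (b)}.
\end{equation}
Otherwise one of these statements fails along a sequence with $\de\to0$. We may assume that the parameters converge, and that they stay on a single face if a sign fails. We may also assume that $a\tr v$ converges in $L^2$, and its limit again has the form considered in Step 1. Proposition~\ref{thin}, with (a) and (b), then yields a contradiction.

\emph{Step 4: the fixed point.} Fix such a $\de$. The map $\Psi$ is continuous on $\mathcal B\times\mathcal K$, since the stresses are bounded in $H^6$ and the solution of \eqref{stress} is unique.

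Multiply the six functions in (b), formed from $\mathfrak r^+$, by signs so that each is positive on its lower face and negative on its upper face. Add each function to its parameter, and project the result onto the interval of that parameter. Together with $w\mapsto w^+$, this defines a continuous map of $\mathcal B\times\mathcal K$ into itself. Schauder's theorem gives a fixed point.

The signs prevent the fixed point from lying on a face of $\mathcal B$, so all six functions vanish there. Thus $\mathfrak r_j^+=1$ for each $j$, and
\[
\Psi(v)=\mathcal EV^\flat+w=v.
\]
We have solved \eqref{stress}--\eqref{stokes} with $\tr v\ne0$. The solution is classical, since $v\in H^8$ and $\sigma\in H^7$.

Finally, $\tilde C=ECE$ is bounded and satisfies $(\cT+1)\tilde C-A\tilde C-\tilde CA^{\mathrm t}=E^2$. By Lemma~\ref{stretch},
\[
\tilde C=\int_0^\infty e^{-t}U_tE^2U_t^{\mathrm t}\,dt,
\]
where $U_t$ is the propagator of $A$ over the preceding time interval of length $t$. Hence $C$ is positive definite.
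\end{proof}

The inertial term $\mathrm{Rey}\,(\pd_t+u\cdot\nabla)u$, with Reynolds number $\mathrm{Rey}$, changes $\Psi(v)$ by
\[
-\mathrm{Rey}\,S\big((y-c)\pd_xv-\de s\cdot\nabla v+v_2e_1+\de^2v\cdot\nabla v\big).
\]
For fixed $\de$, this term is continuous on $\mathcal B\times\mathcal K$ and is $O(\mathrm{Rey})$ in $[\,\cdot\,]$. The conditions \eqref{inv} leave a margin, so Step 4 also produces a wave for all sufficiently small $\mathrm{Rey}>0$.

It remains to read off the shape of the solution.

\begin{proof}[Proof of Theorem~\ref{T2}]
At the fixed point, $av_2|_{y=c}=V^\flat+V^\sharp+o(1)$ uniformly as $\de\to0$. This is the first formula, with $\kappa_*=2|Q|\rho$ and $\vartheta=\arg P_2$.

By Step 2 in the proof of Proposition~\ref{thin}, any sequence of our waves with $\de\to0$ has a subsequence along which $\sigma_{11}|_{y=c}$ converges uniformly to the value at $Y=0$ of a solution of \eqref{CL}. By the proof of Lemma~\ref{expand}, this limit is $\sigma^{(1)}_{11}+O(\ep^2)$. Formula \eqref{Rinv} gives $\sigma^{(1)}_{11}|_{Y=0}=16\ep\cos\theta_1+O(\ep^{3/2})$. The second formula follows for large $W_0$.

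The last two bounds restate the estimates $|v|\lesssim1$ from Lemma~\ref{adm} and $\|\sigma\|\lesssim1$ from \eqref{allb}.
\end{proof}

\end{document}
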